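\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\jy}{\langle y\rangle}

\title[Blowup for a higher order parabolic equation]{Blowup profiles and blowup rate for a semilinear parabolic equation of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

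\begin{abstract}
We study the equation
$$\partial_tu=-(-\Delta)^mu+|u|^{p-1}u$$
in $\R^N$, with $p>1$. For odd $m$, Ghoul, Nguyen and Zaag constructed a type I blowup solution with a logarithmically corrected profile. They conjectured that for even $m$ the same profile exists and gives type II blowup. We construct type I, non self-similar, single point blowup solutions for all $m$, $N$ and $p$, with a large family of prescribed profiles. For odd $m$ we obtain the logarithmic profile with an error which is optimal up to a double logarithm. When $(N-2)p<N+2$, we prove that every blowup is of type I, for all $m$, and that the logarithmic profile occurs if and only if $m$ is odd. In particular, the conjecture is false for every $p>1$ in dimensions one and two.
\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the Cauchy problem
\begin{equation}\label{eq:u}
\partial_tu=Au+|u|^{p-1}u,\qquad u(0)=u_0\in L^\infty(\R^N),\qquad A=-(-\Delta)^m,
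\end{equation}
where $u$ is real valued, $p>1$, and $m,N\ge1$ are integers. No parity is imposed on $m$. We write
$$\theta=\frac1{p-1},\qquad \kappa=(p-1)^{-\theta}.$$
Duhamel's formula gives a unique maximal solution on some interval $[0,T)$. If $T<\infty$, we say that $u$ blows up at time $T$. The local theory and scaling then give $\|u(t)\|_{L^\infty}\ge c(T-t)^{-\theta}$. The blowup is of \emph{type I} if also $\|u(t)\|_{L^\infty}\le C(T-t)^{-\theta}$, and of \emph{type II} otherwise.

Much is known for $m=1$. If $(N-2)p<N+2$, all blowup is of type I, by Giga--Kohn \cite{GK} and Giga--Matsui--Sasayama \cite{GMS}. Nonconstant solutions which behave like $\kappa(T-t)^{-\theta}$ near a blowup point were classified by Filippas--Kohn \cite{FK}, Herrero--Vel\'azquez \cite{HV} and Vel\'azquez \cite{V1,V2}. They have either a profile in the variable $x/\sqrt{(T-t)|\log(T-t)|}$, or a flat profile $\kappa(1+P(x)/(T-t))^{-\theta}$, where $P\ge0$ is a homogeneous polynomial of degree at least four. Bricmont--Kupiainen \cite{BK} constructed examples of both kinds, and Merle--Zaag \cite{MZ1} proved the stability of the first; see \cite{DGZ,HNW} for refinements and other proofs. In higher dimensions, Merle--Zaag \cite{MZ2} obtained flat profiles for positive $P$ and for several families of degenerate $P$.

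For $m\ge2$ there is no maximum principle, and no analogue of the Giga--Kohn monotonicity formula is known. Blowup patterns were derived formally by Galaktionov \cite{G1,G2}, and Budd--Galaktionov--Williams \cite{BGW} gave evidence for nonconstant self-similar solutions. The upper bounds on the blowup rate that we know of concern the nonlinearity $|u|^p$ and rest on Fujita type theorems \cite{PX}. The work closest to ours is that of Ghoul--Nguyen--Zaag \cite{GNZ}. Put
\begin{equation}\label{eq:Phi}
\Phi_b(\xi)=\kappa\big(1+b|\xi|^{2m}\big)^{-\theta},\qquad \xi=\frac{x}{[(T-t)|\log(T-t)|]^{1/2m}}.
\end{equation}
For odd $m$, they constructed a solution which blows up only at the origin and satisfies
\begin{equation}\label{eq:GNZ}
\sup_x\big|(T-t)^\theta u(x,t)-\Phi_b(\xi)\big|\le C|\log(T-t)|^{-1/2m},
\end{equation}
with an explicit $b>0$. For even $m$ their constant is negative. They conjectured in \cite[Remark 1.2]{GNZ} that the profile, which is then singular on a sphere, still exists and leads to type II blowup. They also indicated, without proof, that their method extends to flat profiles \cite[Remark 1.5]{GNZ}.

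Our first result is an existence theorem for all $m$. For a homogeneous polynomial $P$ of degree $2m$, set
\begin{equation}\label{eq:Q}
\Qc(P)=\frac{p}{2(p-1)}\big(A(P^2)-2P\,AP\big).
\end{equation}
We have $\Delta^m|x|^{2m}=c_1$ and $\Delta^m|x|^{4m}=c_2|x|^{2m}$, where
$$c_1=\prod_{j=1}^m2j(2j+N-2),\qquad c_2=\prod_{j=m+1}^{2m}2j(2j+N-2)>\binom{2m}{m}c_1\ge2c_1.$$
Hence the only nonzero radial solution of $\Qc(P)=P$ is $B|x|^{2m}$, with
\begin{equation}\label{eq:B}
B=(-1)^{m+1}\frac{2(p-1)}{p\,(c_2-2c_1)}.
\end{equation}
We consider two kinds of functions $\sigma(x,t)$, defined for small $|x|$ and $T-t$.

\smallskip
\noindent\textbf{(F)} \emph{Flat case.} $\sigma=T-t+h(x)$. Here $h$ is smooth near $0$, $h(0)=0$, and for some $K,\nu>2m$,
\begin{equation}\label{eq:h}
h(x)\ge c|x|^K,\qquad |\nabla^jh|\le Ch^{1-j/\nu}\quad\text{for }1\le j<\nu .
\end{equation}

\noindent\textbf{(L)} \emph{Logarithmic case.} $\sigma$ is the small solution of $\sigma=T-t+P(x)/|\log\sigma|$. Here $P$ is a homogeneous polynomial of degree $2m$, positive outside the origin, with $\Qc(P)=P$.

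\begin{theorem}[Blowup with a prescribed profile]\label{th:exist}
Let $m,N\ge1$ and $p>1$, and let $\sigma$ be as in \textup{(F)} or \textup{(L)}. There are $T,r>0$ and $u_0$ in the Schwartz class such that the solution of \eqref{eq:u} has the following properties.

\noindent$(i)$ It blows up at time $T$, only at the origin, and the blowup is of type I.

\noindent$(ii)$ For $|x|\le r$ and $0\le t<T$,
\begin{equation}\label{eq:main}
\left|\frac{u(x,t)}{\kappa\sigma^{-\theta}}-1\right|\le
\begin{cases}
C\sigma^{1-2m/\nu}|\log\sigma|&\text{in case \textup{(F)}},\\[2pt]
C(\log|\log\sigma|)^{j_0}\,|\log\sigma|^{-1}&\text{in case \textup{(L)}},
\end{cases}
\end{equation}
for some integer $j_0$. If $P$ is radial, one can take $j_0=1$.

\noindent$(iii)$ As $t\to T$, $u(t)$ converges locally uniformly in $\R^N\setminus\{0\}$ to a function $u^*$, which satisfies \eqref{eq:main} with $t=T$.
\end{theorem}

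The next two theorems describe which behaviors are possible.

\begin{theorem}[No type II blowup]\label{th:rate}
Let $m\ge1$, $p>1$ and $(N-2)p<N+2$. Every solution of \eqref{eq:u} which blows up in finite time is of type I.
\end{theorem}

We use the similarity variables
\begin{equation}\label{eq:sim}
\tau=T-t,\qquad y=x\tau^{-1/2m},\qquad s=-\log\tau,\qquad w(y,s)=\tau^\theta u(x,t),
\end{equation}
and we write $|P|$ for the maximum modulus of a homogeneous polynomial on the unit sphere.

\begin{theorem}[Classification of profiles]\label{th:class}
Let $m,N\ge1$ and $p>1$. Let $u$ be a type I solution such that $w\to\kappa$ locally uniformly as $s\to\infty$. Then one of the following holds.

\noindent$(a)$ $m$ is odd, and there are homogeneous polynomials $P_s$ of degree $2m$, with $c/s\le|P_s|\le C/s$, such that for every $K$,
$$\sup_{|y|\le Ks^{1/2m}}\big|w(y,s)-\kappa(1+P_s(y))^{-\theta}\big|\to0 .$$
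If $sP_s$ has a limit $P$, then $\Qc(P)=P$. If $N=1$ or $u$ is radial, then $sP_s\to B|y|^{2m}$.

\noindent$(b)$ There is a nonzero homogeneous polynomial $P\ge0$ of degree $k>2m$ such that $\tau^\theta u(\tau^{1/k}z,t)\to\kappa(1+P(z))^{-\theta}$, locally uniformly in $z$.

\noindent$(c)$ For every $\epsilon>0$, $\tau^\theta u\to\kappa$ uniformly on $\{|x|\le\tau^\epsilon\}$.
\end{theorem}

\begin{corollary}[The logarithmic profile]\label{cor}
$(i)$ If $m$ is odd, there is a solution which blows up only at the origin and satisfies
$$\sup_x\big|(T-t)^\theta u(x,t)-\Phi_B(\xi)\big|\le C\,\frac{\log|\log(T-t)|}{|\log(T-t)|},\qquad
u^*(x)\underset{x\to0}\sim\kappa\Big(\frac{B|x|^{2m}}{2m|\log|x||}\Big)^{-\theta}.$$
$(ii)$ Let $u$ blow up at time $T$, and assume that $(N-2)p<N+2$ or that $u$ is of type I. Suppose that for some $b\ne0$ and $\epsilon>0$,
$$\sup_{|\xi|\le\epsilon}\big|(T-t)^\theta u(x,t)-\Phi_b(\xi)\big|\to0\quad\text{as }t\to T.$$
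Then $m$ is odd, $b=B$, and $(T-t)^\theta u(0,t)-\kappa\sim\kappa\theta c_1B/|\log(T-t)|$.
\end{corollary}

\begin{remark}
Theorem \ref{th:rate} and Corollary \ref{cor} disprove the conjecture of \cite{GNZ} whenever $(N-2)p<N+2$. For odd $m$, the corollary improves the rate in \eqref{eq:GNZ} to one which is optimal up to the double logarithm. The proof in \cite{GNZ} is written for $N=1$, where \eqref{eq:B} is their constant. For $m\ge3$ the constant has to be changed in higher dimensions. For example, if $m=3$, then $c_2-2c_1$ equals $663840$ for $N=1$ and $916992$ for $N=2$.
\end{remark}

\begin{remark}
Condition \eqref{eq:h} holds with $\nu=k$ for every homogeneous polynomial of degree $k>2m$ which is positive outside the origin. Thus, in dimension one and in the radial case, all the profiles in $(a)$ and $(b)$ occur. The condition also holds for $h=\sum x_i^{k_i}$ with even $k_i>2m$.

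Degenerate profiles are covered too. Let $P\ge0$ be \emph{any} homogeneous polynomial of even degree $k\ge4m$, and take $h=P+|x|^{k+2}$ and $\nu=k/2+1$. For $2\le j<\nu$ we have $|\nabla^jh|\le C|x|^{k+2-2j}\le Ch^{1-j/\nu}$. Since $P\ge0$, we have $|\nabla P|^2\le CP$ on the unit sphere, so $|\nabla h|^2\le C|x|^{k-2}h\le Ch^{2-2/\nu}$. Hence $P$ occurs in $(b)$ at an isolated blowup point. For $m=1$ this realizes every flat profile in Vel\'azquez's classification, which extends \cite{MZ2}.
\end{remark}

\begin{remark}
Some questions remain open. We do not know whether Theorem \ref{th:rate} holds in the whole Sobolev subcritical range $(N-2m)p<N+2m$. When $(N-2)p\ge N+2$ and $m$ is even, we exclude the logarithmic profile only for type I solutions. Alternative $(c)$ holds for $u=\kappa(T-t)^{-\theta}$, and for $m\ge2$ we do not know whether it holds for any other solution. We do not study stability.
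\end{remark}

\medskip
\noindent\textbf{Strategy of the proof.}

\noindent- \underline{\emph{Construction.}} We build an approximate solution $U$ of arbitrarily high order. Expansions of this kind around an ODE solution were used for wave equations by Kichenassamy--Littman \cite{KL} and Cazenave--Martel--Zhao \cite{CMZ}. Writing $u=U+U^pz$ removes the large potential from the linearized equation. We then find $z$ by a contraction, using Duhamel's formula with its Taylor polynomial at the blowup point subtracted. This replaces the topological argument of \cite{BK,MZ1,GNZ}.

\noindent- \underline{\emph{Blowup rate.}} As in \cite{GK}, we combine a weighted energy with a superlinear differential inequality for a weighted $L^2$ norm. We do so at all scales and with a variable final time, in the spirit of \cite{S}. The obstacle for $m\ge2$ is that the energy flux contains $2m-1$ derivatives. We first rescale the solution so that $|u|\le1$. The equation then bounds the flux by the energy density and the dissipation, as for a second order equation. The energy is therefore almost monotone on cylinders of radius $\lambda$ and duration $\lambda^2$, rather than $\lambda^{2m}$. This is why the exponent $\frac{N+2}{N-2}$ appears for every $m$.

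\noindent- \underline{\emph{Classification.}} We follow the scheme of \cite{FK,HV,V1,V2} in a weighted $L^\infty$ space, where self-adjointness is not needed. By moving the center of the similarity variables we show that the dominant polynomial is asymptotically nonnegative. For even $m$ its spherical mean would have to increase to zero on the center manifold, which is impossible.

\medskip
Section \ref{sec:2} contains the linear theory and the approximate solutions. In Section \ref{sec:3} we derive the main results from four propositions, which are proved in Section \ref{sec:4}.

\section{Spectral analysis and approximate solutions.}\label{sec:2}

We keep the notation \eqref{eq:sim} and set
$$F(u)=|u|^{p-1}u,\qquad\rho=|x|+\tau^{1/2m},\qquad \jy=1+|y|=\rho\,\tau^{-1/2m}.$$
The tensor of all spatial derivatives of order $j$ is denoted by $\nabla^j$. We have
$$e^{tA}g(x)=\int\mathcal K(\zeta)\,g(x+t^{1/2m}\zeta)\,d\zeta,\qquad \widehat{\mathcal K}(\eta)=e^{-|\eta|^{2m}}.$$
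A shift of the contour shows that $\mathcal K$ and all its derivatives are $O(e^{-b|\zeta|})$ for every $b$. We use standard parabolic regularity freely. In particular, $\nabla^ju$ for $j\le2m$ and $\nabla^j\partial_tu$ for $j<2m$ are continuous and bounded on compact subintervals of $(0,T)$.

We also need a form of Taylor's formula. Let $v(x,\tau)$ be a smooth solution of $-\partial_\tau v=Av$ with $\nabla^iv(0,0)=0$ for $i<k$. Then, for $j<2m$,
\begin{equation}\label{eq:taylor}
\rho^j|\nabla^jv(x,\tau)|\le C\sum_{i=k}^{k+2m-1}\rho^i\sup_{|x'|\le|x|,\ 0\le\tau'\le\tau}|\nabla^iv(x',\tau')| .
\end{equation}
This is trivial if $j\ge k$. Otherwise, expand $\nabla^jv$ in $\tau$ with a remainder of order $\lceil(k-j)/2m\rceil$, replace $\partial_\tau$ by $-A$, and expand each coefficient in $x$.

\subsection{The linearized operator.}

The function $w$ solves
\begin{equation}\label{eq:w}
\partial_sw=\Ls w-p\theta w+F(w),\qquad \Ls=A-\frac1{2m}y\cdot\nabla+1.
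\end{equation}
Since $F'(\kappa)=p\theta$, the linearization at $\kappa$ is $\Ls$. Its semigroup is
$$e^{s\Ls}g(y)=e^s\big(e^{(1-e^{-s})A}g\big)(e^{-s/2m}y).$$
For a homogeneous polynomial $P$, let $\psi_P=e^{-A}P$, defined by the finite exponential series. These are the eigenfunctions found in \cite{G1}. Let $\Pi_kg=\psi_P$, where $P$ is the term of degree $k$ in the Taylor series of $e^Ag$ at $0$. Finally, put
$$\|g\|_{(b)}=\sup_ye^{-b|y|}|g(y)|,\qquad\|g\|=\|g\|_{(1)},\qquad s_*=2m\log2 .$$
The $\Pi_k$ are projections of finite rank, $\Pi_j\Pi_k=0$ for $j\ne k$, and $\|\Pi_kg\|\le C\|g\|_{(b)}$ for every $b$.

\begin{lemma}[Semigroup estimates]\label{lem:semi}
$(i)$ $\Pi_ke^{s\Ls}=e^{s\Ls}\Pi_k=e^{(1-k/2m)s}\Pi_k$.

\noindent$(ii)$ If $\Pi_jg=0$ for all $j<k$, then $\|e^{s\Ls}g\|\le C_ke^{(1-k/2m)s}\|g\|$ for $s\ge0$.

\noindent$(iii)$ If $q$ is bounded and $|\partial_sq-\Ls q|\le C_0|q|$ on $[s-s_*,s]$, then $\|q(s)^2\|\le C\|q(s-s_*)\|^2$.
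\end{lemma}

\begin{proof}
Item $(i)$ follows from $e^Ae^{s\Ls}g=e^s(e^Ag)(e^{-s/2m}\,\cdot)$. The decay of $\mathcal K$ gives
\begin{equation}\label{eq:hyper}
\|e^{s\Ls}g\|_{(be^{-s/2m})}\le Ce^s\|g\|_{(b)},\qquad0<b\le1 ,
\end{equation}
which implies $(ii)$ for $s\le1$. For $s\ge1$, apply \eqref{eq:taylor} to $v=e^{(1-\tau)A}g$ at $x=e^{-s/2m}y$, $\tau=e^{-s}$. This gives
$$|e^{s\Ls}g(y)|\le Ce^{(1-k/2m)s}\jy^{k+2m}\exp(e^{-1/2m}|y|)\,\|g\|,$$
and $(ii)$ follows. For $(iii)$, let $n(s')=\|q(s-s_*+s')\|_{(e^{-s'/2m})}$. Duhamel's formula and \eqref{eq:hyper} give $n(s')\le Cn(0)+C\int_0^{s'}n$ on $[0,s_*]$. Hence $\|q(s)\|_{(1/2)}=n(s_*)\le Cn(0)$.
\end{proof}

Item $(iii)$ plays the role of the delayed regularizing estimate of \cite{HV}.

\subsection{Approximate blowup solutions.}

Let $\ell=|\log\sigma|$. In case (L), $\sigma$ is well defined because $(\sigma-\tau)\ell$ has positive derivative in $\sigma$ on $(\tau,e^{-2}]$. From $\tau\le\sigma\le\tau+P$ and $\sigma\ell=\tau\ell+P$ we get, for small $\rho$,
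\begin{equation}\label{eq:sigma}
\sigma\ell\ge c\max(\tau s,\rho^{2m}),\qquad c|\log\rho|\le\ell\le C|\log\rho|\qquad\text{in case (L)}.
\end{equation}

\begin{lemma}[Approximate solutions of any order]\label{lem:app}
For every $n$ there is a function $U=\kappa\sigma^{-\theta}(1+a)$, smooth for $\tau\ge0$ and $\rho>0$ small, such that $|a|$ is bounded by the right hand side of \eqref{eq:main}. Moreover, with $\Rc=\partial_tU-AU-U^p$ and $1\le j\le2m$,
\begin{align*}
&|\Rc|\le C\sigma^nU^p,&&|\nabla^jU|\le C\sigma^{-j/\nu}U&&\text{in case \textup{(F)}},\\
&|\Rc|\le C\ell^{-n-2}U^p,&&|\nabla^jU|\le C_*\frac{|x|^{2m-j}}{\sigma\ell}U&&\text{in case \textup{(L)}}.
\end{align*}
The constant $C$ and the range of $\rho$ depend on $n$, but $C_*$ does not.
\end{lemma}

\begin{proof}
In both cases,
\begin{equation}\label{eq:res}
\frac{\Rc}{\kappa\sigma^{-\theta-1}}=\sigma^{1+\theta}\partial_t\big(\sigma^{-\theta}(1+a)\big)-\theta(1+a)^p-\sigma^{1+\theta}A\big(\sigma^{-\theta}(1+a)\big).
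\end{equation}

\noindent\emph{Case \textup{(F)}.} We use $(x,\sigma)$ as coordinates. Then $\partial_t$ becomes $-\partial_\sigma$, and $\nabla$ becomes $\nabla+\nabla h\,\partial_\sigma$. Say that a smooth function $g(x)$ has order $r$ if $|\nabla^jg(x)|\le C_j\sigma^{r-j/\nu}$ for all $j$, whenever $h(x)<\sigma\le1$. By \eqref{eq:h}, $h$ has order $1$. Let $\Fc_r$ be the space of finite sums of terms $g(x)\sigma^i(\log\sigma)^l$, where $i\in\mathbb Z$, $l\ge0$ and $g$ has order $r-i$.

Elements of $\Fc_r$ are $O(\sigma^r\ell^l)$ for some $l$, and $\Fc_r\Fc_{r'}\subset\Fc_{r+r'}$. The operator $\sigma^\theta(\nabla+\nabla h\,\partial_\sigma)\sigma^{-\theta}$ maps $\Fc_r$ to $\Fc_{r-1/\nu}$. So $\sigma^{1+\theta}A\sigma^{-\theta}$ maps $\Fc_r$ to $\Fc_{r+\delta_0}$, where $\delta_0=1-2m/\nu>0$. Finally, $1+\sigma\partial_\sigma$ maps $\Fc_r$ onto itself, and inverting it raises the power of $\log\sigma$ by at most one.

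Insert $a=\sum_{j\ge1}a_j$, with $a_j\in\Fc_{j\delta_0}$, in \eqref{eq:res} and expand $(1+a)^p$. Give $a_j$ the weight $j$ and $\sigma^{1+\theta}A\sigma^{-\theta}$ the weight $1$. The terms of weight $j$ are $-(1+\sigma\partial_\sigma)a_j+\Gamma_j$, where $\Gamma_j\in\Fc_{j\delta_0}$ depends only on $a_1,\dots,a_{j-1}$. We choose $a_j$ to cancel them, and stop when $j\delta_0\ge n$. Since $\Gamma_1$ contains no logarithm, $a=O(\sigma^{\delta_0}\ell)$. The other bounds follow from the mapping properties above.

\smallskip
\noindent\emph{Case \textup{(L)}.} We use the coordinates $\ell$ and $z=x(\sigma\ell)^{-1/2m}$. Since $\tau=\sigma(1-P(z))$, the point $z$ stays in the compact set $\{P\le1\}$. Put
$$J=1-\frac{P(z)}\ell,\qquad\Dc_0=\frac{z\cdot\nabla_z}{2m},\qquad\Dc=\partial_\ell+\Big(1-\frac1\ell\Big)\Dc_0 .$$
Differentiating $\tau=\sigma-P(x)/\ell$ gives $\sigma\partial_t=J^{-1}\Dc$ and $(\sigma\ell)^{1/2m}\nabla_x=\nabla_z-J^{-1}\nabla P(z)\Dc$. Hence
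\begin{equation}\label{eq:Y}
\begin{gathered}
\nabla_x^j(\sigma^{-\theta}g)=\sigma^{-\theta}(\sigma\ell)^{-j/2m}\,Y_{j-1}\cdots Y_0\,g,\\
Y_i=\nabla_z-J^{-1}\nabla P(z)\Big(\Dc+\theta+\frac i{2m}\Big(1-\frac1\ell\Big)\Big).
\end{gathered}
\end{equation}
Each $Y_i$ lowers degrees in $z$ by one, modulo $2m$. The right hand side of \eqref{eq:res} becomes
$$J^{-1}(\theta+\Dc)(1+a)-\theta(1+a)^p-\ell^{-1}\Ac(1+a),$$
where $\Ac$ is the contraction of $Y_{2m-1}\cdots Y_0$ which corresponds to $A$.

We look for a formal series $a=\sum_{j\ge1}\ell^{-j}a_j$. Here $a_j$ is a polynomial in $z$ and $X=\log\ell$, and all its degrees in $z$ are multiples of $2m$. After expanding $J^{-1}$ and $(1+a)^p$, the coefficient of $\ell^{-j}$ is $(\Dc_0-1)a_j+\Gamma_j$. The term $\Gamma_j$ is a polynomial of the same kind, and it depends only on $a_1,\dots,a_{j-1}$. We can cancel this coefficient exactly when $\Gamma_j$ has no part of degree $2m$ in $z$. The part $\pi_j$ of degree $2m$ of $a_j$ then remains free.

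Let $\Ac_0$ be obtained from $\Ac$ by replacing $J$, $\Dc$, $\ell^{-1}$ with $1$, $\Dc_0$, $0$. The same formulas arise from the choice $\sigma=\tau+P(x)$, $z=x\sigma^{-1/2m}$. Taking $\tau=1$ there, we find
$$\Ac_01=(1+P)^{1+\theta}A(1+P)^{-\theta}=-\theta AP+\theta\Qc(P)(z)+O(|z|^{4m}).$$
Since $\Qc(P)=P$, the polynomial $\Gamma_1=\theta P-\Ac_01$ has no part of degree $2m$. This determines $a_1-\pi_1$, which is independent of $X$ and equals $\theta AP$ at $z=0$.

Suppose that $a_1,\dots,a_{j-1}$ and $a_j-\pi_j$ are known. Up to terms of degree at least $4m$, the terms of $\Gamma_{j+1}$ which contain $\pi_j$ are
$$(\partial_X-j-1)\pi_j-p\theta(AP)\pi_j-\Ac_0\pi_j .$$
So the condition on $\Gamma_{j+1}$ reads $(\partial_X+M_j)\pi_j=g_j(X)$. Here $M_j$ is a constant linear map on homogeneous polynomials of degree $2m$, and $g_j$ is a known polynomial in $X$. Such a system always has a polynomial solution, as one sees by putting $M_j$ in Jordan form. This completes the induction. If $P$ is radial, we can take all $a_j$ radial. The equation for $\pi_1$ is then scalar and $g_1$ is constant, so $\pi_1$ has degree at most one in $X$.

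We truncate the series at $j=n+2$. As $z$ is bounded, the estimates of $a$ and $\Rc$ follow. For $1\le j\le2m$, the function $Y_{j-1}\cdots Y_0(1+a)$ is a polynomial in $z$, $J^{-1}$, $\ell^{-1}$ and $X$ whose degrees in $z$ are at least $2m-j$. The contribution of $a$ to it is $o(|z|^{2m-j})$ as $\ell\to\infty$. So \eqref{eq:Y} gives the bound on $\nabla^jU$, with $C_*$ independent of $n$.
\end{proof}

\section{Proof of the main results up to technical estimates.}\label{sec:3}

\subsection{Existence.}

\begin{proposition}[Correction of the approximate solution]\label{pr:corr}
Let $U$ be given by Lemma \ref{lem:app}, with $n$ large. There are $r,T>0$ and a solution $u$ of \eqref{eq:u} on $[0,T)$, with Schwartz initial data, which is bounded on $\{|x|\ge r\}\times[0,T)$. For $|x|\le r$ it satisfies $|u/U-1|\le C\sigma$ in case \textup{(F)}, and $|u/U-1|\le C\ell^{-2}$ in case \textup{(L)}.
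\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:exist} assuming Proposition \ref{pr:corr}]
Item $(ii)$ follows from the proposition and the bound on $a$. It implies $(i)$, because $\sigma\ge\tau$, $\sigma=\tau$ at $x=0$, and $\sigma$ is bounded below away from $x=0$. Outside any neighborhood of the origin $u$ is bounded, hence H\"older continuous up to time $T$ by interior regularity. This gives $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} $(i)$]
Take $P=B|x|^{2m}$ in case (L). At $t=T$ we have $\sigma\ell=P(x)$, so $\ell\sim2m|\log|x||$. This gives the behavior of $u^*$. For $|x|\le r$, put $X=\sigma/\tau$ and $\Xi=1+P(x)/(\tau s)$, so that $\Phi_B(\xi)=\kappa\Xi^{-\theta}$. We have $\ell=s-\log X$ and $X\ell/s\le\Xi\le X$. If $\log X\le s/2$, then
$$|\Xi^{-\theta}-X^{-\theta}|\le CX^{-\theta}\frac{\log X}s\le\frac Cs,\qquad|\tau^\theta u-\kappa X^{-\theta}|\le C\frac{\log s}s .$$
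If $\log X\ge s/2$ or $|x|\ge r$, both $\tau^\theta u$ and $\Phi_B(\xi)$ are $O(s^\theta e^{-\theta s/2})$.
\end{proof}

\subsection{The blowup rate.}

Let $\gamma=\frac{p+1}{p-1}=1+2\theta$. The condition $(N-2)p<N+2$ means that $N<2\gamma$. Put $\phi_\lambda(x)=\exp(-\sqrt{1+|x|^2/\lambda^2})$ and
$$\Hc(\lambda)=\lambda^{2\gamma-N}\min_{-2\lambda^2\le t\le-\lambda^2}\int\phi_\lambda\big(|\nabla^mu(t)|^2+|u(t)|^{p+1}\big)\,dx .$$

\begin{proposition}[Change of scale for the local energy]\label{pr:energy}
There are $\lambda_*,C\ge1$, depending only on $m,N,p$, with the following property. Let $\lambda\ge\lambda_*$. Let $u$ be a solution on an open time interval containing $[-2\lambda^2,0]$, with $|u|\le1$ on $\R^N\times[-2\lambda^2,0]$. Then, for $0<\eta\le\frac12$,
\begin{gather}
\Hc(\eta\lambda)\le C\eta^{2\gamma-N}\Hc(\lambda)+C\eta^{-N},\label{eq:step}\\
\int_{-\lambda^2}^{-\lambda^2/2}\!\!\int\phi_\lambda|\partial_tu|^2\,dx\,dt\le C\lambda^{N-2\gamma}\big(\Hc(\lambda)+1\big).\label{eq:diss}
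\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:rate} assuming Proposition \ref{pr:energy}]
After a shift in time, we may assume that $u$ is a solution slightly before $t=0$. In this proof the constants may depend on $u$. The function $M(t)=\sup_{0\le t'\le t}\|u(t')\|_{L^\infty}^{p-1}$ is continuous and nondecreasing, and it tends to infinity. We claim that there is $K$ such that, for all $T'<T$ close to $T$,
\begin{equation}\label{eq:double}
M\big(T'-K/M(T')\big)\le\tfrac14M(T').
\end{equation}
Write $M=M(T')$. Take $x_0\in\R^N$ and $t_0\in[T/2,T'-K/M]$, and set
$$v(x,t)=M^{-\theta}u(x_0+M^{-1/2m}x,\ t_0+t/M).$$
This is a solution with $|v|\le1$ for $-Mt_0\le t\le K$. At time $-Mt_0$ we have $|\nabla^mv|^2+|v|^{p+1}\le CM^{-\gamma}$. So the quantity $\Hc$ associated with $v$ satisfies $\Hc(\lambda_0)\le C$, where $2\lambda_0^2=Mt_0$.

Since $N<2\gamma$, we can fix $\eta_0\le\frac12$ for which the factor $C\eta_0^{2\gamma-N}$ in \eqref{eq:step} is at most $\frac12$. Estimate \eqref{eq:step} at $\lambda=\lambda_0$ bounds $\Hc$ on $[\eta_0\lambda_0/2,\lambda_0/2]$. Iterating $\Hc(\eta_0\lambda)\le\frac12\Hc(\lambda)+C$ then gives
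\begin{equation}\label{eq:allscales}
\Hc(\lambda)\le C\qquad\text{for }\lambda_*\le\lambda\le\tfrac14\sqrt{MT}.
\end{equation}
The same argument applies to $v(x,t+K)$. The constant does not depend on $x_0$, $t_0$, $T'$ or $K$.

Let $\lambda_1\ge\lambda_*$ and $K\ge2\lambda_1^2$, and let $M$ be large in terms of $K$. By \eqref{eq:allscales} there is $t_1\in[-2\lambda_1^2,0]$ with $\int_{|x|<1}|v(t_1)|^{p+1}\le C\lambda_1^{N-2\gamma}$. By \eqref{eq:diss} for $v(x,t+K)$, with $\lambda^2=2K$,
$$\int_{-K}^0\int_{|x|<1}|\partial_tv|^2\le CK^{N/2-\gamma}.$$
Therefore
$$\|v(0)\|_{L^2(|x|<1)}\le C\lambda_1^{(N-2\gamma)/(p+1)}+C\lambda_1K^{(N-2\gamma)/4}.$$
We make this as small as we like by choosing first $\lambda_1$ and then $K$. Since $|v|\le1$ on $[-1,0]$, we have $|\nabla v(0)|\le C$. So for a suitable $K$ we get $|v(0,0)|^{p-1}\le\frac14$, that is, $|u(x_0,t_0)|^{p-1}\le M/4$. For large $M$ this also holds when $t_0\le T/2$. This proves \eqref{eq:double}.

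Let $T_j$ be the first time at which $M(t)=2^j$. For large $j$, \eqref{eq:double} gives $T_{j+1}-T_j\le K2^{-j-1}$, so $T-T_j\le K2^{-j}$. For $t\in[T_j,T_{j+1}]$ we conclude that $M(t)\le2^{j+1}\le2K/(T-t)$.
\end{proof}

\subsection{Classification.}

\begin{proposition}[Behavior on the parabolic scale]\label{pr:inner}
Under the assumptions of Theorem \ref{th:class}, the function $q=w-\kappa$ satisfies one of the following as $s\to\infty$.

\noindent$(a')$ $\|q+\kappa\theta\psi_{P_s}\|=O(|P_s|^2)$, where $P_s\neq0$ is homogeneous of degree $k=2m$, $P_s\to0$, and
\begin{equation}\label{eq:ode}
\frac{d}{ds}P_s=-\Qc(P_s)+O(|P_s|^3).
\end{equation}
$(b')$ $\|q+\kappa\theta\psi_{P_s}\|=o(|P_s|)$, where $P_s=e^{(1-k/2m)s}P$ and $P\ne0$ is homogeneous of degree $k>2m$.

\noindent$(c')$ $\|q\|=O(e^{-\mu s})$ for every $\mu$.
\end{proposition}

\begin{proposition}[Comparison with ODE solutions]\label{pr:shadow}
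Let $K>1$ and $S\ge0$. Let $\tilde w$ solve \eqref{eq:w} on $[-s_*,S]$, with $|\tilde w|\le C_0$. Let $\bar w(s)=\kappa(1+de^s)^{-\theta}$, where $|d|e^S\le K$ and $1+de^S\ge1/K$. There is $C$, depending only on $K,C_0,m,N,p$, with the following property. If $\|\tilde w-\bar w\|\le\delta$ on $[-s_*,0]$ and $\delta e^S\le1/C$, then $\|\tilde w(S)-\bar w(S)\|\le C\delta e^S$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:class} assuming Propositions \ref{pr:inner} and \ref{pr:shadow}]
For $y_0\in\R^N$, the function
$$\tilde w(y,s')=w(y+y_0e^{s'/2m},s+s')$$
corresponds to a translate of $u$. So it solves \eqref{eq:w}, and it has the same bound as $w$. In case $(c')$, apply Proposition \ref{pr:shadow} with $|y_0|\le1$, $d=0$ and $S=js$, for any fixed $j$. We get $\tau^\theta u\to\kappa$ uniformly on $|x|\le\tau^{1/(2m(j+1))}$, which is $(c)$. From now on we assume $(a')$ or $(b')$.

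\smallskip
\noindent\emph{Step 1: extension to large $y$.} Take $y_0=R\zeta$, with $|\zeta|=1$ and $R\ge1$, and take $d=R^kP_s(\zeta)$. For $-s_*\le s'\le0$ we have $P_{s+s'}=e^{(1-k/2m)s'}P_s+o(|P_s|)$ and
$$\big\|\psi_{P_s}(\cdot+y_0e^{s'/2m})-de^{ks'/2m}\big\|\le CR^{k-1}|P_s|.$$
Also $\bar w(s')=\kappa-\kappa\theta de^{s'}+O(d^2)$. Hence $\|\tilde w-\bar w\|\le CR^{k-1}|P_s|$ on $[-s_*,0]$, once $s$ is large in terms of $R$. For $R$ large in terms of $K$, Proposition \ref{pr:shadow} gives
\begin{equation}\label{eq:ext}
\Big|w(Re^{S/2m}\zeta,s+S)-\kappa\big(1+R^ke^SP_s(\zeta)\big)^{-\theta}\Big|\le\frac{C_K}R,
\end{equation}
whenever $S\ge0$, $R^ke^S|P_s|\le K$ and $1+R^ke^SP_s(\zeta)\ge1/K$.

\smallskip
\noindent\emph{Step 2: positivity.} We claim that
\begin{equation}\label{eq:pos}
\min_{|\zeta|=1}P_s(\zeta)\ge-o(|P_s|).
\end{equation}
If not, there are $c>0$, arbitrarily large times $s$ and unit vectors $\zeta$ with $P_s(\zeta)\le-c|P_s|$. Take $K>1/c$ such that $\kappa K^\theta>\sup|w|+1$, and then $R$ large. For such $s$ and $\zeta$, choose $S\ge0$ with $1+R^ke^SP_s(\zeta)=1/K$. Then $R^ke^S|P_s|\le1/c$, and \eqref{eq:ext} gives a value of $w$ larger than $\sup|w|$. This is absurd.

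\smallskip
\noindent\emph{Step 3: the profile.} We show that $w(y,\bar s)-\kappa(1+P_{\bar s}(y))^{-\theta}\to0$ as $\bar s\to\infty$, uniformly on $\{|y|^k|P_{\bar s}|\le K\}$. This is clear for $|y|\le R$. Otherwise write $y=Re^{S/2m}\zeta$ and $s=\bar s-S$. Then $S\le\frac{2m}k\log(K/|P_{\bar s}|)$.

In case $(b')$ this gives $S\le(1-\frac{2m}k)\bar s+C$. In case $(a')$, the function $1/|P_s|$ is Lipschitz by \eqref{eq:ode}. So $S=O(\log\bar s)$, and since $S|P_{\bar s}|\to0$, we have $P_s=P_{\bar s}+o(|P_{\bar s}|)$. In both cases $s\to\infty$ and $R^ke^S|P_s|\le2K$. Moreover, by \eqref{eq:pos},
$$R^ke^SP_s(\zeta)=P_{\bar s}(y)+o(1)\ge-o(1).$$
We apply \eqref{eq:ext}, let $\bar s\to\infty$, and then let $R\to\infty$. In case $(b')$ we have $P_s(y)=P(x)/\tau$, so $(b)$ is proved.

\smallskip
\noindent\emph{Step 4: parity.} Assume $(a')$, and let a bar denote the mean over the unit sphere. Averaging over rotations commutes with $\Delta$, so
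$$\overline{\Qc(P)}=(-1)^{m+1}\frac p{2(p-1)}\big(c_2\,\overline{P^2}-2c_1\,\overline P^{\,2}\big).$$
The last factor is at least $(c_2-2c_1)\overline{P^2}\ge c|P|^2$. By \eqref{eq:pos} and the equivalence of norms, $\overline{P_s}\ge c|P_s|>0$ for large $s$. So \eqref{eq:ode} gives
$$c\,\overline{P_s}^{\,2}\le(-1)^m\frac d{ds}\overline{P_s}\le C\,\overline{P_s}^{\,2}.$$
A positive function which tends to zero cannot be increasing. Hence $m$ is odd, and integration gives $c/s\le|P_s|\le C/s$. If $sP_s\to P$, integrating \eqref{eq:ode} from $s$ to $\infty$ gives $P=\Qc(P)$. If $N=1$ or $u$ is radial, then $P_s=b(s)|y|^{2m}$ with $b'=-b^2/B+O(b^3)$, so $sb(s)\to B$. This proves $(a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} $(ii)$]
By Theorem \ref{th:rate}, $u$ is of type I in either case. The assumption gives $w\to\kappa$ locally uniformly. Alternatives $(b)$ and $(c)$ would imply $w\to\kappa$ uniformly on $\{|\xi|\le\epsilon\}$, which contradicts $b\ne0$. So $(a)$ holds, $m$ is odd, and $sP_s\to b|y|^{2m}$. The equation $\Qc(P)=P$ gives $b=B$. Finally, $(a')$ gives $w(0,s)-\kappa=\kappa\theta AP_s+O(s^{-2})\sim\kappa\theta c_1B/s$.
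\end{proof}

\section{Proof of the technical estimates.}\label{sec:4}

\subsection{Control of the correction.}

Here we prove Proposition \ref{pr:corr}. Let $W(\rho)=W_0(\min(\rho,\rho_0))$, where
\begin{align*}
&L=\lceil2K\rceil,&&W_0(\rho)=\rho^L,&&\rho_0=1&&\text{in case (F)},\\
&L=2m,&&W_0(\rho)=\rho^{2m}|\log\rho|^{-n},&&\rho_0=e^{-2n}&&\text{in case (L)}.
\end{align*}
The function $W$ is nondecreasing, $W(\rho)/\rho^L$ is nondecreasing on $(0,\rho_0]$, and
\begin{equation}\label{eq:W}
W(\lambda\rho)\le\lambda^{L+1/2}W(\rho)\qquad\text{for }\lambda\ge1 .
\end{equation}
We work in the Banach space of functions $z$ on $\R^N\times\{0<\tau\le T\}$ such that $\nabla^jz$ is continuous for $j<2m$ and
$$\|z\|_W=\sum_{j<2m}\sup_{x,\tau}\frac{\tau^{j/2m}|\nabla^jz|}{W(\rho)}<\infty .$$
Put $\omega=\min(\jy^{2m}/s,\jy^{-1})$. In case (L), $C_*$ denotes constants independent of $n$. No constant depends on $T$.

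\begin{lemma}[A right inverse of $\partial_t-A$]\label{lem:lin}
Let $T$ be small, depending on $n$. There is a linear map $\Sc$ such that $z=\Sc f$ solves $\partial_tz=Az+f$ with Schwartz initial data, and such that the following hold for continuous $f$.

\noindent$(i)$ If $|f|\le\tau^{\delta-1}W$ with $0<\delta<1$, then $\|\Sc f\|_W\le CT^\delta$.

\noindent$(ii)$ In case \textup{(L)}, if $|f|\le\omega W/\tau$, then $\|\Sc f\|_W\le C_*/n$.
\end{lemma}

\begin{proof}
For $|\beta|\le L$, choose a real function $g_\beta$ with $\widehat{g_\beta}\in C_c^\infty$ and $\partial^\alpha g_\beta(0)=\delta_{\alpha\beta}$ for $|\alpha|\le L$. One can take polynomial multiples of a single such function which is nonzero at $0$. Then $e^{-\tau A}g_\beta$ is bounded in the Schwartz class for $0\le\tau\le1$. Define
$$v_{\tau'}(\tau)=e^{(\tau'-\tau)A}f(\tau'),\qquad \tilde v_{\tau'}(\tau)=\sum_{|\beta|\le L}\partial^\beta v_{\tau'}(0,0)\,e^{-\tau A}g_\beta,$$
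$$\Sc f(\tau)=\int_\tau^Tv_{\tau'}(\tau)\,d\tau'-\int_0^T\tilde v_{\tau'}(\tau)\,d\tau' .$$
The estimates below show that the second integral converges. It is then a Schwartz solution of the homogeneous equation, so only the bounds need to be proved.

Let $\bar\omega(\tau)=\tau^\delta$ in $(i)$ and $\bar\omega(\tau)=1/|\log\tau|$ in $(ii)$. Put $\mu(\tau)=\bar\omega(\tau)W(\tau^{1/2m})/\tau$. By \eqref{eq:W}, $|f|\le\mu(\tau)\jy^{L+1+2m}$. The decay of $\mathcal K$ then gives
\begin{equation}\label{eq:v}
|\nabla^iv_{\tau'}(x,\tau)|\le C_i\,\tau'^{-i/2m}\mu(\tau')\qquad\text{for }|x|\le\tau'^{1/2m},\ \tau\le\tau'/2 ,
\end{equation}
with $C_i$ independent of $n$. Fix $(x,\tau)$ and $j<2m$, and let $\tau_1=\min(2\rho^{2m},T)$. We split $\tau^{j/2m}\nabla^j\Sc f(x,\tau)$ into three parts.

\smallskip
\noindent- \emph{The terms $v_{\tau'}-\tilde v_{\tau'}$ with $\tau'>\tau_1$.} The derivatives of this difference up to order $L$ vanish at $(0,0)$. The difference satisfies \eqref{eq:v} for $i>L$, because $\tau'\le1$. By \eqref{eq:taylor} and \eqref{eq:W}, these terms contribute at most
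$$C\int_{\tau_1}^T\Big(\frac\rho{\tau'^{1/2m}}\Big)^{L+1}\mu(\tau')\,d\tau'\le C\bar\omega(T)W(\rho)\int_{2\rho^{2m}}^\infty\Big(\frac\rho{\tau'^{1/2m}}\Big)^{1/2}\frac{d\tau'}{\tau'}\le C\bar\omega(T)W(\rho).$$

\noindent- \emph{The terms $\tilde v_{\tau'}$ with $\tau'\le\tau_1$.} Let $\rho_1=\min(\rho,1)$ and $r_1=\tau_1^{1/2m}$, so that $r_1\le\min(2\rho_1,\rho_0)$. By \eqref{eq:taylor}, $\tau^{j/2m}|\nabla^je^{-\tau A}g_\beta|\le C_*\rho_1^{|\beta|}$. With \eqref{eq:v}, these terms contribute at most
$$C_*\rho_1^L\int_0^{\tau_1}\tau'^{-L/2m}\mu(\tau')\,d\tau'\le\rho_1^L\,\frac{W(r_1)}{r_1^L}\times\begin{cases}CT^\delta&\text{in }(i),\\C_*/n&\text{in }(ii).\end{cases}$$
In $(ii)$ we used $\int_{s_1}^\infty s^{-n-1}ds=s_1^{-n}/n$. Now $\rho_1^LW(r_1)/r_1^L\le2W(\rho)$. This is clear in case (F). In case (L) with $\rho\le\rho_0$, it follows from the monotonicity of $W(\rho)/\rho^L$ and \eqref{eq:W}. In case (L) with $\rho\ge\rho_0$, the left side is at most $|\log T^{1/2m}|^{-n}$, which is less than $W(\rho_0)$ for small $T$.

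\smallskip
\noindent- \emph{The terms $v_{\tau'}$ with $\tau<\tau'\le\tau_1$.} Let $\rho'$ be the value of $\rho$ at the point $(x+(\tau'-\tau)^{1/2m}\zeta,\tau')$. Then
$$\rho/(1+|\zeta|)\le\rho'\le3(1+|\zeta|)\rho .$$
Interpolating between the two terms in $\omega$ gives $\omega\le s^{-1/(4m+2)}\jy^{-1/2}$. So at that point,
$$|f|\le C(1+|\zeta|)^{L+1}W(\rho)\,\varepsilon_T\Big(\frac{\tau'}{\tau_1}\Big)^{\delta'}\frac1{\tau'} .$$
Here $(\varepsilon_T,\delta')=(T^\delta,\delta)$ in $(i)$, and $(\varepsilon_T,\delta')=(|\log T|^{-1/(4m+2)},\frac1{4m})$ in $(ii)$. These terms therefore contribute at most
$$C\varepsilon_TW(\rho)\int_\tau^{\tau_1}\Big(\frac\tau{\tau'-\tau}\Big)^{j/2m}\Big(\frac{\tau'}{\tau_1}\Big)^{\delta'}\frac{d\tau'}{\tau'}\le C\varepsilon_TW(\rho).$$
Adding the three parts and taking $T$ small proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:corr}]
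Let $n\ge\max(L,4)$, and let $r$ be small, depending on $n$. Take a smooth cutoff $0\le\chi(x)\le1$, equal to $1$ for $|x|\le r$ and supported in $|x|<2r$. Put $G=\chi U^p+1-\chi$, and look for $u=\chi U+Gz$. The equation becomes $\partial_tz=Az+f(z)$, where
\begin{align*}
f(z)={}&\big(G^{-1}A(Gz)-Az\big)+\big(F'(\chi U)-G^{-1}\partial_tG\big)z\\
&+G^{-1}\big(F(\chi U+Gz)-F(\chi U)-F'(\chi U)Gz\big)-G^{-1}\big((\partial_t-A)(\chi U)-F(\chi U)\big).
\end{align*}
The first term contains at most $2m-1$ derivatives of $z$. We claim that there is $\delta\in(0,1)$ such that, for $\|z\|_W,\|\tilde z\|_W\le1$,
\begin{equation}\label{eq:lip}
|f(0)|\le\Omega\,\frac W\tau,\qquad|f(z)-f(\tilde z)|\le\Omega\,\frac W\tau\,\|z-\tilde z\|_W .
\end{equation}
Here $\Omega=C\tau^\delta$ in case (F), and $\Omega=C_*\omega+C\tau^\delta$ in case (L).

For $|x|\ge r$, the functions $\chi U$, $G$, $G^{-1}$ and their derivatives are bounded, and $W$ is bounded below. So \eqref{eq:lip} holds there with $\Omega=C\tau^{1/2m}$.

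For $|x|\le r$ we have $G=U^p$, and the large potential cancels:
$$F'(U)-G^{-1}\partial_tG=-p\,\frac{AU+\Rc}U .$$
Moreover $U^{p-1}|z|\le CW/\sigma$. This is $O(\sigma)$ in case (F), because $\sigma\ge c\rho^K$. It is $O(\ell^{1-n})$ in case (L), by \eqref{eq:sigma}. In particular it is small, so the derivative in $z$ of the third term of $f$ is $O(W/\sigma^2)$. Finally, $\nabla^jG/G$ is a sum of products of factors $\nabla^iU/U$ whose orders add up to $j$. So it suffices to estimate the quantities
$$\tau^{j/2m}\frac{|\nabla^jU|}U\quad(1\le j\le2m),\qquad\frac{\tau|\Rc|}U,\qquad\frac{\tau W}{\sigma^2},\qquad\frac{\tau|\Rc|}{WU^p}.$$

In case (F), Lemma \ref{lem:app} bounds the first by $C\tau^{1/2m-1/\nu}$. The others are at most $C\tau$, since $c\rho^K\le\sigma\le C\rho$.

In case (L), Lemma \ref{lem:app} and \eqref{eq:sigma} bound the first by $C_*\min(\jy^{2m-j}/s,\jy^{-j})\le C_*\omega$, and we note that $\omega\le1$. The others are at most $C\jy^{-2m}|\log\rho|^{-2}$. Since $s=2m|\log\rho|+2m\log\jy\le C\jy|\log\rho|$, this is at most $C\omega/|\log\rho|$. It is thus at most $\omega$ for small $r$ and $T$. This proves \eqref{eq:lip}.

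We now choose $n$ large, then $r$ small, and then $T$ small. By Lemma \ref{lem:lin}, $\|\Sc f(0)\|_W\le\frac12$ and the map $z\mapsto\Sc f(z)$ is $\frac12$-Lipschitz on the unit ball. So it has a fixed point there. The corresponding $u$ is a distributional solution which is bounded and continuous on $\R^N\times[0,T']$ for each $T'<T$. Hence it is the solution of \eqref{eq:u} with data $u(0)$, which is a Schwartz function. It is bounded for $|x|\ge r$, and $|u/U-1|=U^{p-1}|z|$ for $|x|\le r$. The bounds on $U^{p-1}|z|$ above finish the proof.
\end{proof}

\subsection{Control of the local energy.}

\begin{proof}[Proof of Proposition \ref{pr:energy}]
Write $\phi=\phi_\lambda$ and $\|g\|_\phi^2=\int\phi|g|^2$. For $\lambda\ge1$ and $j\ge1$ we have $|\nabla^j\phi|\le C_j\lambda^{-1}\phi$. Put
$$I=\|u\|_\phi^2,\quad D=\|\nabla^mu\|_\phi^2,\quad V=\int\phi|u|^{p+1},\quad H=D+V,\quad E=\frac D2-\frac V{p+1}.$$

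\noindent\emph{Step 1: two differential inequalities.} An integration by parts gives
$$\|\nabla^ju\|_\phi^2\le C\|\nabla^{j-1}u\|_\phi\big(\|\nabla^{j+1}u\|_\phi+\|\nabla^ju\|_\phi\big).$$
By induction, uniformly in $\lambda\ge1$,
\begin{equation}\label{eq:interp}
\|\nabla^ju\|_\phi\le\epsilon\|\nabla^ku\|_\phi+C_\epsilon\|\nabla^iu\|_\phi\qquad\text{for }i\le j<k\le 2m .
\end{equation}
Next, we use the identity
$$\int\phi(\partial_ag\,\partial_b\tilde g-\partial_bg\,\partial_a\tilde g)=\int g(\partial_b\phi\,\partial_a\tilde g-\partial_a\phi\,\partial_b\tilde g)$$
to exchange $m$ pairs of indices in $\|\nabla^{2m}u\|_\phi^2$. This gives
$$\|\nabla^{2m}u\|_\phi^2\le\|Au\|_\phi^2+C\|\nabla^{2m-1}u\|_\phi\|\nabla^{2m}u\|_\phi .$$
Since $|u|\le1$, we have $\|F(u)\|_\phi^2\le V$. This is the only place where the bound on $u$ is used. With the equation and \eqref{eq:interp}, we obtain
\begin{equation}\label{eq:flux}
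\sum_{j=m}^{2m}\|\nabla^ju\|_\phi\le C\big(\|\partial_tu\|_\phi+H^{1/2}\big).
\end{equation}
We differentiate $E$ and integrate by parts $m$ times. For large $\lambda$, \eqref{eq:flux} gives
\begin{equation}\label{eq:E}
E'\le-\|\partial_tu\|_\phi^2+\frac C\lambda\|\partial_tu\|_\phi\sum_{j=m}^{2m-1}\|\nabla^ju\|_\phi\le-\frac12\|\partial_tu\|_\phi^2+\frac C{\lambda^2}H .
\end{equation}
In the same way, using \eqref{eq:interp},
$$\tfrac12I'\ge V-D-C\lambda^{-1}D^{1/2}\big(D^{1/2}+I^{1/2}\big).$$
Since $V-D=-\frac{p+3}2E+\frac{p-1}4D+\frac{p-1}{2(p+1)}V$, we get for large $\lambda$
\begin{equation}\label{eq:I}
I'\ge cH-(p+3)E-C\lambda^{-2}I .
\end{equation}

\noindent\emph{Step 2: normalization.} From now on we use the time $t/\lambda^2\in[-2,0]$, which we still call $t$. We multiply $E$ and $H$ by $\lambda^{2\gamma-N}$, and $I$ by $\lambda^{2\gamma-N-2}$, without changing their names. We also put $\Theta=\frac12\lambda^{2\gamma-N+2}\|\partial_tu\|_\phi^2$, where $\partial_tu$ is the derivative in the original time. Since $\int\phi=C\lambda^N$, H\"older's inequality becomes
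$$I\le CH^{2/(p+1)},\qquad\text{so that}\qquad I\le\epsilon H+C_\epsilon .$$
Hence \eqref{eq:E} and \eqref{eq:I} give
\begin{equation}\label{eq:system}
E'\le-\Theta+CH,\qquad I'\ge cH-(p+3)E-C,
\end{equation}
with constants independent of $\lambda$.

\smallskip
\noindent\emph{Step 3: conclusion.} Let $\tilde E=E-C_1I$, with $C_1$ large. By \eqref{eq:system},
\begin{equation}\label{eq:Et}
\tilde E'\le-\Theta-H+(p+3)C_1(\tilde E+C_1I)+C\le-\Theta+(p+3)C_1\tilde E+C .
\end{equation}
Choose $t_0\in[-2,-1]$ with $H(t_0)=\Hc(\lambda)$, and put $\Gc=\Hc(\lambda)+1$. Gronwall's lemma gives $\tilde E\le C\Gc$ on $[t_0,0]$. We insert $E\le C\Gc+C_1I$ in \eqref{eq:system} and absorb $I$ again. This gives
\begin{equation}\label{eq:super}
I'\ge cH-C\Gc\ge c'I^{(p+1)/2}-C\Gc\qquad\text{on }[t_0,0].
\end{equation}
If $c'I^{(p+1)/2}\ge2C\Gc$ at some time $t$, then $I'\ge\frac{c'}2I^{(p+1)/2}$ from then on. As $I$ is finite up to time $0$, this forces $I(t)\le C|t|^{-2\theta}$. So in all cases
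$$I(t)\le C\Gc^{2/(p+1)}+C|t|^{-2\theta}.$$
Now average \eqref{eq:super} over $[-2\eta^2,-\eta^2]$ and use Young's inequality. We find a time $t_1$ in this interval with
$$H(t_1)\le C\Gc+C\eta^{-2}\big(\Gc^{2/(p+1)}+\eta^{-4\theta}\big)\le C\Gc+C\eta^{-2\gamma}.$$
Since $\phi_{\eta\lambda}\le\phi_\lambda$, we have $\Hc(\eta\lambda)\le\eta^{2\gamma-N}H(t_1)$. This proves \eqref{eq:step}.

For $\eta=\frac12$ we have $t_1\ge-\frac12$ and $-\tilde E(t_1)\le C(H(t_1)+1)\le C\Gc$. Integrating \eqref{eq:Et} over $[t_0,t_1]$ gives $\int_{-1}^{-1/2}\Theta\le C\Gc$, which is \eqref{eq:diss}.
\end{proof}

\subsection{Control of the dynamics near the constant solution.}

\begin{proof}[Proof of Proposition \ref{pr:inner}]
The function $q$ is bounded, $\|q(s)\|\to0$, and
$$\partial_sq=\Ls q+g,\qquad |g|\le Cq^2,\qquad g=\frac p{2\kappa}q^2+O(|q|^3).$$
By Lemma \ref{lem:semi} $(iii)$,
\begin{equation}\label{eq:delay}
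\|g(s)\|\le C\|q(s-s_*)\|^2 .
\end{equation}
Let $\mu_0=\frac1{8m}$. We distinguish two cases.

\smallskip
\noindent- \emph{The case $\|q\|=O(e^{-\mu_0s})$.} Let $\mu^*$ be the supremum of the $\mu$ for which $\|q\|=O(e^{-\mu s})$. If $\mu^*=\infty$, we have $(c')$. Otherwise choose $\mu\in(\mu^*/2,\mu^*)$ such that $4m\mu$ is not an integer. Then $\|g\|=O(e^{-2\mu s})$. We integrate the equations for the $\Pi_kq$ with $\frac k{2m}-1<2\mu$, and use Lemma \ref{lem:semi} $(ii)$ for the remainder. This gives
$$q=\sum_{k/2m-1<2\mu}e^{(1-k/2m)s}\psi_{P^{(k)}}+O(e^{-2\mu s})$$
in the norm $\|\cdot\|$, with $P^{(k)}$ homogeneous of degree $k$. Since $q\to0$, we have $P^{(k)}=0$ for $k\le2m$. Since $2\mu>\mu^*$, some $P^{(k)}$ is nonzero. The first one gives $(b')$.

\smallskip
\noindent- \emph{The remaining case.} Fix $s_0>-\log T$ and put
$$Z(s)=\sup_{s'\ge s_0}e^{-\mu_0|s-s'|}\|q(s')\|.$$
Then $Z\to0$ and $Z(s')\le e^{\mu_0|s-s'|}Z(s)$. The function $e^{\mu_0s}Z(s)$ is nondecreasing and unbounded, so it tends to infinity. By \eqref{eq:delay}, $\|g\|\le CZ^2$.

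Define $P_s$ by $\Pi_{2m}q=-\kappa\theta\psi_{P_s}$. We integrate the equations for the modes $k<2m$ from $s=\infty$. For the part of $q$ beyond the modes $k\le2m$ we use Lemma \ref{lem:semi} $(ii)$. Since $2\mu_0<\frac1{2m}$, we get for large $s$
\begin{equation}\label{eq:center}
\|q+\kappa\theta\psi_{P_s}\|\le Ce^{-s/2m}+C\int_{s_0}^\infty e^{-|s-s'|/2m}Z(s')^2\,ds'\le CZ(s)^2,\qquad\Big|\frac d{ds}P_s\Big|\le CZ(s)^2 .
\end{equation}
Let $s'$ be a point at which the supremum defining $Z(s)$ is attained. Then $s'\to\infty$ as $s\to\infty$, because $e^{\mu_0s}Z(s)\to\infty$. Also
$$Z(s')=\|q(s')\|=e^{\mu_0|s-s'|}Z(s).$$
By \eqref{eq:center}, $|P_{s'}|\ge cZ(s')$ and
$$|P_{s'}-P_s|\le C\Big|\int_s^{s'}Z^2\Big|\le o(1)\,e^{\mu_0|s-s'|}Z(s)=o(Z(s')).$$
Hence $|P_s|\ge cZ(s)>0$ for large $s$, and \eqref{eq:center} gives the first estimate in $(a')$. It follows that
$$\Big\|g-\frac{p\kappa\theta^2}2\psi_{P_s}^2\Big\|_{(3)}\le C|P_s|^3 .$$
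Since $\psi_P=P-AP$ in degree $2m$, the part of degree $2m$ of $e^A\psi_P^2$ is $A(P^2)-2P\,AP$. So the equation $\frac d{ds}\Pi_{2m}q=\Pi_{2m}g$ is \eqref{eq:ode}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:shadow}]
The function $\bar w$ solves \eqref{eq:w}. On $[-s_*,S]$ it is bounded above and below by positive constants, and $|\bar w-\kappa|\le Ce^{s-S}$. So $q=\tilde w-\bar w$ is bounded and satisfies
$$|\partial_sq-\Ls q|\le Ce^{s-S}|q|+Cq^2 .$$
Let $Z(s)=\sup_{-s_*\le s'\le s}e^{-s'}\|q(s')\|$. Duhamel's formula and Lemma \ref{lem:semi} $(ii)$, $(iii)$ give
$$Z(s)\le C\delta+C\int_0^se^{s'-S}\big(Z(s')+e^SZ(s')^2\big)\,ds',\qquad0\le s\le S .$$
As long as $e^SZ\le1$, Gronwall's lemma gives $Z\le C\delta$, with $C$ independent of $S$. If $\delta e^S$ is small, this bound persists up to $s=S$ by continuity. Hence $\|q(S)\|\le C\delta e^S$.
\end{proof}

\end{document}
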